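\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cross}{Cross}

\title{\bf Anderson localization up to the classical percolation threshold for Gaussian potentials under semiclassical asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the operator $-\hbar^2\Delta+V$ on $\R^d$, where $V$ is a stationary Gaussian field. Ziman, and Zallen and Scher, predicted that for small $\hbar$ the mobility edge lies at the level $E_p$ where the set $\{V\le E\}$ begins to percolate. We prove the localization half of this prediction. For small $\hbar$, localization holds up to any energy below the annulus-crossing threshold $E_*$, which equals $E_p$ whenever the percolation transition is sharp. The covariance may change sign, may be analytic, and may decay as slowly as $(\log|x|)^{-1-\eps}$. The argument has three parts.

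The first part shows, by Gaussian concentration, that the classically allowed region is sparse on all scales. The second controls resonances, using a rapidly decorrelating component split off from the spectral measure. The third combines the two to obtain pure point spectrum, eigenfunction decay at a rate of order at least $1/\hbar$, and strong dynamical localization.

As examples, we treat the Mat\'ern and generalized Cauchy covariances, all negative energies for smooth isotropic planar fields, and all energies below $E_p$ for the Bargmann--Fock field in every dimension $d\ge2$.
\end{abstract}

\section{Introduction}

A classical particle of energy $E$ in a random landscape $V$ stays in one component of $\{V\le E\}$. It is therefore trapped when $E$ is below the percolation threshold $E_p$ of these sets. A quantum particle tunnels through every barrier, but it can be trapped by interference (Anderson, 1958). Ziman (1968) and Zallen and Scher (1971) proposed that the classical and quantum thresholds agree when $V$ varies slowly on the scale of the wavelength. For $-\hbar^2\Delta+V$ this is the limit $\hbar\to0$, which is also the strong disorder limit $g\to\infty$ of $-\Delta+gV$. The relation between the two thresholds is still studied in physics (Filoche et al., 2023; Vrech et al., 2025).

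One half of the prediction asserts extended states above $E_p$. For $d\ge3$ this is a form of the extended states conjecture. For $d=2$ it is expected to fail, and a recent preprint (OpenAI, 2026) gives pure point spectrum at all energies for the planar lattice model with independent uniform potential. The other half asserts localization at every energy below $E_p$. We know of no published proof of it for a Gaussian potential in dimension $d\ge2$.

Rigorous results for such potentials rest on the multiscale analysis of Fr\"ohlich and Spencer (1983) and von Dreifus and Klein (1989, 1991). Fischer, Leschke and M\"uller (2000) proved pure point spectrum at sufficiently negative energies under either of two hypotheses. In the first, the covariance is the autocorrelation of a nonnegative function decaying with exponent larger than $13d/2+1$. In the second, it is nonnegative and decays with exponent larger than $4d+3/2$, and the field is strongly mixing. They left open exponential decay of the eigenfunctions and localization at strong disorder. Ueki (2004) obtained exponential and dynamical localization at low energies for finite-range Gaussian potentials.

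These results concern the tail of the spectrum, where a cube of the initial size is unlikely to have any eigenvalue. At a fixed energy below $E_p$ and for small $\hbar$, a typical large cube has of order $\hbar^{-d}$ eigenvalues per unit volume below that energy. Semiclassical localization near the bottom of the spectrum of a displacement model was proved by Klopp (1993). Percolation was used to start a multiscale analysis by Combes and Hislop (1996) and Wang (1997), for alloy-type potentials in a strong magnetic field.

Our main result, Theorem~\ref{main}, is the following. Let $E_*\le E_p$ be the level below which $\{V\le E\}$ is unlikely to cross large annuli. For each $\theta<E_*$ there are $c,C_0>0$ such that, for all $\hbar\in(0,1]$, the spectrum in
\[
(-\infty,\ \theta-C_0\hbar]
\]
is pure point and dynamically localized, and the eigenfunctions decay at rate at least $c\sqrt{\theta-E}/\hbar$. A deterministic magnetic field is allowed. We assume only continuous paths, a lower bound on the spectral measure near the origin, and an integral condition that holds if the covariance is $O((\log|x|)^{-\gamma})$ with $\gamma>1$.

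Letting $\hbar\to0$ proves the localization half of the prediction for every such field with $E_*=E_p$. This equality is known for large classes of fields (Severo, 2022; Muirhead, Rivera and Vanneuville, 2023; Muirhead, 2024). The theorem also gives the exponential decay asked for by Fischer, Leschke and M\"uller, and localization at strong disorder below the percolation threshold.

A subcritical crossing can be much less rare in a strongly correlated field than in a short-range one, and distant cubes need not be close to independent. We therefore run two separate inductions over the same scales. The first handles crossings and uses no independence. The second handles resonances and is carried out conditionally on the long-range part of the field. A deterministic argument joins them.

Section 2 gives the setting and the classical tools. Sections 3 and 4 contain the two inductions. Section 5 proves the main theorem, Section 6 gives examples, and Section 7 lists what remains open.

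\section{Gaussian potentials, percolation thresholds and Schr\"odinger operators}

For points of $\R^d$, $|x|$ and $\dist$ refer to the maximum norm. Gradients are measured in the Euclidean norm $|\cdot|_2$. We write $Q_R(x)=\{y:|y-x|<R\}$, and $\|\psi\|_B$ for the norm of $L^2(B)$.

Let $V$ be a centered stationary Gaussian field on $\R^d$, with covariance
\[
K(x)=\E V(0)V(x)=\int e^{i\omega\cdot x}\,\nu(d\omega),
\]
and put $\rho(t)=\sup_{|x|\ge t}|K(x)|$. Throughout the paper we assume:
\begin{itemize}
\item[(A1)] $V$ has continuous sample paths.
\item[(A2)] On some neighborhood of $0$, $\nu$ dominates a positive multiple of Lebesgue measure.
\item[(A3)] $\displaystyle\int_2^\infty\sqrt{\frac{\rho(t)}{\log t}}\,\frac{dt}{t}<\infty$.
\end{itemize}
Unless stated otherwise, $C$ denotes constants that depend only on $d$ and $K$. By (A1), $\sup_{Q_1(0)}|V|$ has Gaussian tails. Hence $V(x)=O(\sqrt{\log|x|})$ almost surely, and
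\begin{equation}\label{sup}
\E\sup_{Q_R(x)}|V|\le C\sqrt{\log R},\qquad R\ge2 .
\end{equation}

Let $\Cross(E,R)$ be the event that a path in $\{V\le E\}$ joins $\overline{Q_R(0)}$ to $\partial Q_{2R}(0)$. Define
\begin{align*}
E_*&=\sup\Big\{E:\ \liminf_{R\to\infty}\PP(\Cross(E,R))=0\Big\},\\
E_p&=\inf\big\{E:\ \{V\le E\}\text{ has an unbounded path component with positive probability}\big\}.
\end{align*}
Then $E_*\le E_p$.

Let $\hbar\in(0,1]$ and let $A\in C^1(\R^d;\R^d)$ be deterministic. The reader may take $A=0$. We put
\[
\Pi=-i\hbar\nabla-A,\qquad H=\Pi^2+V .
\]
By the growth bound on $V$, $H$ is almost surely essentially self-adjoint on $C_c^\infty(\R^d)$ (Ikebe and Kato, 1962). A \emph{solution at energy $E$} is a function $\psi\in L^2_{\rm loc}(\R^d)$ with $(H-E)\psi=0$ in the sense of distributions. It belongs to $H^2_{\rm loc}$ by elliptic regularity. Integration by parts gives, for every real, compactly supported Lipschitz function $\zeta$,
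\begin{equation}\label{agmon}
\|\Pi(\zeta\psi)\|^2+\int(V-E)\zeta^2|\psi|^2=\hbar^2\int|\nabla\zeta|_2^2\,|\psi|^2 .
\end{equation}
We shall use the Feynman--Kac formula and the diamagnetic inequality, which bounds the modulus of the heat kernel by the heat kernel for $A=0$ (Simon, 1979).

Two further classical results are needed. The first is Gaussian concentration (Ibragimov, Sudakov and Tsirelson, 1976; Bogachev, 1998). Let $\mathcal H$ be the reproducing kernel Hilbert space of $K$.

\begin{theo}\label{conc}
Let $\Phi$ be a Borel function on $C(\R^d)$ with $|\Phi(v+h)-\Phi(v)|\le a\|h\|_{\mathcal H}$ for all $v\in C(\R^d)$ and $h\in\mathcal H$. Then $\E e^{t(\Phi(V)-\E\Phi(V))}\le e^{t^2a^2/2}$ for all real $t$. In particular,
\[
\PP\big(\Phi(V)\ge\E\Phi(V)+s\big)\le e^{-s^2/(2a^2)},\qquad s\ge0,
\]
and any $N$ such functions satisfy $\E\max_i\Phi_i(V)\le\max_i\E\Phi_i(V)+a\sqrt{2\log N}$.
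\end{theo}

The second is the expansion in generalized eigenfunctions (Poerschke, Stolz and Weidmann, 1989).

\begin{theo}\label{expansion}
Let $I\subset\R$ be a Borel set such that $(1+|x|)^{-s}\one_I(H)$ is Hilbert--Schmidt. There is a Borel set $I_0\subset I$ with $\one_{I\setminus I_0}(H)=0$ such that every $E\in I_0$ has a solution $\psi\ne0$ with $(1+|x|)^{-s}\psi\in L^2$.
\end{theo}

The next lemma verifies its hypothesis.

\begin{lemma}\label{trace}
For $E_0\in\R$ and a bounded Borel set $B$, let $\mathcal T(B)=\tr\big(\one_B\one_{(-\infty,E_0]}(H)\one_B\big)$. Then $\E\mathcal T(B)^2\le C'\,\mathrm{vol}(B)^2$, where $C'$ depends on $d,K,\hbar,E_0$. In particular, Theorem~\ref{expansion} applies almost surely with $I=(-\infty,E_0]$ and $s=(d+1)/2$.
\end{lemma}

\begin{proof}
The operators $H_N=\Pi^2+\max(V,-N)$ converge to $H$ on the core $C_c^\infty$, hence in the strong resolvent sense. With $f(\lambda)=\min(1,e^{E_0-\lambda})$, Fatou's lemma, the diamagnetic inequality and the Feynman--Kac formula give
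\[
\mathcal T(B)\le\liminf_N\tr\big(\one_Bf(H_N)\one_B\big)\le \frac{e^{E_0}}{(4\pi\hbar^2)^{d/2}}\int_B\mathsf E_y\,e^{-\int_0^1V(\beta_t)dt}\,dy .
\]
Here $\mathsf E_y$ averages over a Brownian bridge $\beta$ from $y$ to $y$. The bound follows from Jensen's inequality and $\E e^{-2V(0)}<\infty$. It implies that $\sum_{z\in\Z^d}(1+|z|)^{-d-1}\mathcal T(Q_1(z))$ is almost surely finite.
\end{proof}

Assumption (A2) enters only through the following decomposition.

\begin{lemma}\label{split}
The field can be realized as
\[
V(x)=W(x)+\sum_{z\in\Z^d}\xi_z\,u(x-z),
\]
where the $\xi_z$ are independent standard normal variables, $W$ is a continuous field independent of them, and $u\ge0$ is continuous. The sum $\sum_zu(x-z)$ equals a constant $u_0>0$. For all large $L$ and all $x$,
\begin{equation}\label{tail}
\sum_{z\notin Q_{4L}(x)}\ \sup_{y\in Q_{3L}(x)}u(y-z)\le e^{-\sqrt L}.
\end{equation}
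\end{lemma}

\begin{proof}
For $\alpha,\alpha'>0$ let
\[
u(x)=\alpha'\prod_{i=1}^d\prod_{j\ge1}\left(\frac{\sin(\alpha j^{-3/2}x_i)}{\alpha j^{-3/2}x_i}\right)^2 .
\]
Every factor of the double product is at most $1$, and at least $\lfloor(\alpha|x|/e)^{2/3}\rfloor$ of them are at most $e^{-2}$. This gives \eqref{tail}.

For small $\alpha$, the support of $\widehat u$ lies in $(-\pi,\pi)^d$ and in the neighborhood of (A2). Poisson summation then gives
\[
\sum_zu(x-z)=\int u,\qquad \sum_zu(x-z)u(y-z)=\int u(x-t)u(y-t)\,dt .
\]
So $\sum_z\xi_zu(\cdot-z)$ is stationary, with spectral density $(2\pi)^{-d}|\widehat u|^2$. For small $\alpha'$ this density is dominated by $\nu$. Take for $W$ an independent Gaussian field whose spectral measure is the difference. The sum has the law of $V$, and $W$ has a continuous version because it is a difference of two fields that have one.
\end{proof}

\section{Sparsity of the classically allowed region under logarithmic decay of correlations}

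Fix an integer $J\ge100$ and a real number $L_0\ge J^4$. Define
\[
J_0=J,\qquad J_{n+1}=\lfloor J_n^{3/2}\rfloor,\qquad L_{n+1}=J_n^2L_n,\qquad \kappa_n=\prod_{k<n}\Big(1-\frac{10}{J_k}\Big).
\]
By induction,
\begin{equation}\label{scales}
J_{n+1}\ge J_n^{4/3},\qquad J_n^4\le L_n\le L_0J_n^6,\qquad L_{n+1}\le L_n^{3/2},\qquad \tfrac12\le\kappa_n\le1 .
\end{equation}

To a point $x\in\R^d$ at level $n$ we attach the cube $\Lambda_n(x)=Q_{3L_n}(x)$. The \emph{children} of a point $x$ at level $n+1$ are the following points at level $n$:
\[
y=x+2L_nk,\qquad k\in\Z^d,\quad 2|k|+3\le3J_n^2 .
\]
They satisfy $\Lambda_n(y)\subset\Lambda_{n+1}(x)$, and there are at most $(3J_n^2)^d\le L_n^d$ of them. Points at level $n$ are \emph{separated} if their mutual distances are at least $8L_n$.

Let $b\ge1$. Let $\Phi:C(\R^d)\to[0,1]$ satisfy $|\Phi(v)-\Phi(v')|\le b\sup_{\Lambda_0(0)}|v-v'|$, and put $X(x)=\Phi(V(x+\cdot))$. With $w_n(x)=L_n^{-1}\sup_{\Lambda_n(x)}|V|$, define
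\begin{equation}\label{Y}
Y_0(x)=\max\{w_0(x),X(x)\},\qquad
Y_{n+1}(x)=\max\Big\{w_{n+1}(x),\ \max_S\frac1{J_n}\sum_{y\in S}Y_n(y)\Big\},
\end{equation}
where $S$ runs over the sets of $J_n$ separated children of $x$. Our first result says that $Y_n$ stays small if $X$ is small on average.

\begin{theo}\label{sparse}
For every $b\ge1$ there are $J\ge100$, $\delta>0$ and $L_*\ge J^4$ such that, if $L_0\ge L_*$ and $\E X(0)\le\delta$, then
\[
\PP\big(Y_n(x)\ge\tfrac12\big)=O(L_n^{-p})\qquad\text{for every }p>0 .
\]
\end{theo}

\begin{proof}
By induction, $Y_n(x)$ is a $b$-Lipschitz function of $V$ for the supremum norm on $\Lambda_n(x)$. Its Lipschitz constant along $\mathcal H$ is much smaller. Let $h\in\mathcal H$ and let $S$ be as in \eqref{Y}. For $y\in S$ choose $x_y\in\overline{\Lambda_n(y)}$ and a sign $s_y$ with $s_yh(x_y)=\sup_{\Lambda_n(y)}|h|$. The points $x_y$ are at mutual distance at least $2L_n\ge J_{n+1}$. Therefore
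\[
\frac1{J_n}\sum_{y\in S}\sup_{\Lambda_n(y)}|h|
=\Big\langle h,\frac1{J_n}\sum_{y\in S}s_yK(\cdot-x_y)\Big\rangle_{\mathcal H}
\le\Big(\frac{K(0)}{J_n}+\rho(J_{n+1})\Big)^{1/2}\|h\|_{\mathcal H}.
\]
Adding $h$ to $V$ changes $w_{n+1}(x)$ by at most $\sqrt{K(0)}\,\|h\|_{\mathcal H}/L_{n+1}$, which is smaller. So for $n\ge1$, Theorem~\ref{conc} applies to $Y_n(x)$ with
\[
a_n=b\,\big(K(0)/J_{n-1}+\rho(J_n)\big)^{1/2}.
\]

The law of $Y_n(x)$ does not depend on $x$. Bounding each average in \eqref{Y} by the maximum over all children, we obtain
\begin{align*}
\E Y_1&\le\E w_1+(3J^2)^d(\delta+\E w_0),\\
\E Y_{n+1}&\le\E w_{n+1}+\E Y_n+a_n\sqrt{2d\log(3J_n^2)},\qquad n\ge1 .
\end{align*}
Since $\rho$ is nonincreasing and $\log J_{n-1}\le\frac34\log J_n$,
\[
\sqrt{\rho(J_n)\log J_n}\le C\int_{J_{n-1}}^{J_n}\sqrt{\frac{\rho(t)}{\log t}}\,\frac{dt}t .
\]
Consequently,
\begin{equation}\label{series}
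\sum_{n\ge1}a_n\sqrt{2d\log(3J_n^2)}\le Cb\left(\sum_{n\ge0}\sqrt{\frac{\log J_n}{J_n}}+\int_J^\infty\sqrt{\frac{\rho(t)}{\log t}}\,\frac{dt}t\right).
\end{equation}
By (A3) we can fix $J$ so that this is at most $1/8$. By \eqref{sup} we can then choose $\delta$ and $L_*$ so that $(3J^2)^d(\delta+\E w_0)+\sum_{n\ge1}\E w_n\le1/8$. Thus $\E Y_n\le1/4$ for all $n\ge1$, and Theorem~\ref{conc} gives
\[
\PP\big(Y_n(x)\ge\tfrac12\big)\le\exp\big(-1/(32a_n^2)\big).
\]
The convergence of \eqref{series} forces $a_n^2\log J_n\to0$. By \eqref{scales}, also $a_n^2\log L_n\to0$, which proves the theorem.
\end{proof}

We now choose $X$ so that it detects crossings. Following Muirhead, Rivera and Vanneuville (2023), we work with the level at which a crossing first occurs. For $r\in[0,1]$ let
\[
T_r(x)=\inf_\Gamma\ \max_{y\in\Gamma}\ \min_{|y'-y|\le3r}V(y'),
\]
where $\Gamma$ runs over the paths in $\overline{Q_{2L_0}(x)}$ from $\overline{Q_{L_0}(x)}$ to $\partial Q_{2L_0}(x)$. This is a $1$-Lipschitz function of $V$ for the supremum norm on $\Lambda_0(x)$. Given $\theta\in\R$, we may therefore take
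\begin{equation}\label{X}
X(x)=\min\big\{1,\ \big(1-b(T_r(x)-\theta)\big)_+\big\}.
\end{equation}
It equals $1$ if $T_r(x)\le\theta$, and $0$ if $T_r(x)\ge\theta+1/b$.

A first consequence is that the range of energies below $E_*$ is not empty. Results of this type under polylogarithmic decay were proved, by sprinkling, by Muirhead (2023) and Muirhead and Severo (2024).

\begin{lemma}\label{finite}
$E_*>-\infty$.
\end{lemma}

\begin{proof}
Take $b=r=1$ and $L_0=L_*$, and take $\theta$ so negative that $\E X(0)\le\delta$. We claim that $Y_n(x)\ge1$ whenever a path in $\{V\le\theta\}$ joins $\overline{Q_{L_n}(x)}$ to $\partial Q_{2L_n}(x)$. Theorem~\ref{sparse} then gives $\PP(\Cross(\theta,L_n))\to0$.

The claim is clear for $n=0$. At level $n+1$, the path meets $\partial Q_{2jL_n}(x)$ for every integer $j\in[J_n^2/2,J_n^2]$. So it meets $\overline{Q_{L_n}(y)}$ for a child $y$ with $|y-x|=2jL_n$. It also leaves $Q_{2L_n}(y)$, because its diameter exceeds $4L_n$. Choosing $J_n$ values of $j$ at mutual distance at least $4$ gives $J_n$ separated children with $Y_n\ge1$.
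\end{proof}

\noindent\textbf{Choice of parameters.} From now on we fix $\theta<E_*$ and $b\ge1$ with $\theta+1/b<E_*$. We take $J$, $\delta$ and $L_*$ from Theorem~\ref{sparse}, and choose $L_0\ge L_*$ with
\[
\PP\big(\Cross(\theta+1/b,L_0)\big)<\delta .
\]
Arbitrarily large values of $L_0$ qualify. Below we impose finitely many further lower bounds on $L_0$, signalled by the words ``for $L_0$ large''. They depend only on $d$, $K$ and $\theta$.

Finally, $T_r\to T_0$ as $r\to0$, by (A1). The event $T_0(0)<\theta+1/b$ implies $\Cross(\theta+1/b,L_0)$. By dominated convergence we can fix $r\in(0,1]$ such that \eqref{X} satisfies $\E X(0)\le\delta$. None of these choices involves $\hbar$ or $A$.

\section{Resonances conditionally on the long-range part of the potential}

Let $n_1$ be the first $n$ with $L_n\ge1/\hbar$. In this section $n\ge n_1$, and $\eps_n=\exp(-L_n^{1/4})$.

As in Kirsch, Stollmann and Stolz (1998), we cut off the influence of distant variables $\xi_z$. On $\Lambda_n(x)$ put
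\[
V^{n,x}=W+\sum_{z\in Q_{4L_n}(x)}\xi_zu(\cdot-z),\qquad
\tau_n(x)=\sup_{y\in\Lambda_n(x)}\sum_{z\notin Q_{4L_n}(x)}|\xi_z|\,u(y-z).
\]
Then $|V-V^{n,x}|\le\tau_n(x)$ on $\Lambda_n(x)$. By \eqref{tail} and Markov's inequality,
\begin{equation}\label{tau}
\PP(\tau_n(x)>\eps_n)\le\exp\big(L_n^{1/4}-L_n^{1/2}\big).
\end{equation}

Let $\lambda_1(n,x)\le\lambda_2(n,x)\le\cdots$ be the Dirichlet eigenvalues of $\Pi^2+V^{n,x}$ on $\Lambda_n(x)$. The following estimate is of the type introduced by Wegner (1981).

\begin{lemma}\label{wegner}
For every $k$ and every interval $I$, we have $\PP(\lambda_k(n,x)\in I\mid W)\le CL_n^{d/2}|I|$.
\end{lemma}

\begin{proof}
Let $N\le(9L_n)^d$ be the number of lattice points in $Q_{4L_n}(x)$. For these points write $\xi_z=N^{-1/2}\eta+\xi_z'$, where $\eta=N^{-1/2}\sum_z\xi_z$ is standard normal and independent of $(\xi',W)$. For $L_0$ large, Lemma~\ref{split} gives $\sum_{z\in Q_{4L_n}(x)}u(\cdot-z)\ge u_0/2$ on $\Lambda_n(x)$. By the min--max principle, $\lambda_k$ increases with $\eta$ at rate at least $u_0/(2\sqrt N)$. Hence the values of $\eta$ with $\lambda_k\in I$ have Lebesgue measure at most $2\sqrt N|I|/u_0$.
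\end{proof}

We call $x$ \emph{$(n,E)$-resonant} if $|\lambda_k(n,x)-E|<2\eps_n$ for some $k\le L_n^{3d}$. We call $x$ \emph{$(n,E)$-singular} if at least one of the following holds:
\begin{enumerate}
\item $x$ is $(n,E)$-resonant;
\item $n>n_1$ and $|\xi_z|>L_n$ for some $z\in Q_{4L_n}(x)$;
\item $n>n_1$ and $x$ has four separated children that are $(n-1,E)$-singular.
\end{enumerate}
The set of $E$ for which $x$ is $(n,E)$-singular is open. It is determined by $W$ and the $\xi_z$ with $z\in Q_{4L_n}(x)$. For separated points these sets are therefore conditionally independent given $W$. This allows the argument of von Dreifus and Klein (1989) for pairs of cubes.

\begin{theo}\label{pairs}
For $L_0$ large, $n\ge n_1$ and $|x-y|\ge8L_n$, almost surely
\[
\PP\big(\text{for some $E$, both $x$ and $y$ are $(n,E)$-singular}\mid W\big)\le q_n:=\exp\big(-(\log L_n)^{3/2}\big).
\]
\end{theo}

\begin{proof}
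If both points are $(n,E)$-resonant, then $|\lambda_j(n,x)-\lambda_k(n,y)|<4\eps_n$ for some $j,k\le L_n^{3d}$. By Lemma~\ref{wegner} and conditional independence, this has conditional probability at most $CL_n^{7d}\eps_n\le q_n/4$. This settles the case $n=n_1$.

Let $n>n_1$. The probability that alternative 2 holds at $x$ or at $y$ is at most $4(9L_n)^de^{-L_n^2/2}\le q_n/4$. If alternative 3 holds, split the four children into two pairs. Each pair realizes the event of the theorem at level $n-1$, and the two events are conditionally independent. So the conditional probability that alternative 3 holds at $x$ or at $y$, for some $E$, is at most
\[
2L_{n-1}^{4d}\,q_{n-1}^2\le q_n/2 .
\]
The last inequality holds for $L_0$ large, because $\log L_n\le\frac32\log L_{n-1}$ and $(3/2)^{3/2}<2$. Adding the three bounds completes the induction.
\end{proof}

We call a cube $\Lambda$ \emph{$(L,E)$-regular} if $|V|\le L$ on $\Lambda$ and
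\[
\|(H-E)\varphi\|\ge e^{-L^{1/4}}\|\varphi\|\quad\text{for all $\varphi\in H^2$ with compact support in $\Lambda$.}
\]
This property passes to subcubes, with the same $L$. The next lemma records the deterministic consequences of nonsingularity.

\begin{lemma}\label{regular}
Let $L_0$ be large and $E\le\theta$. Suppose that $x$ is not $(n,E)$-singular and that $\tau_n(x)\le\eps_n$.
\begin{enumerate}
\item If $w_n(x)\le1$, then $\Lambda_n(x)$ is $(L_n,E)$-regular.
\item If $n>n_1$, every child $y$ of $x$ satisfies $\tau_{n-1}(y)\le\eps_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda_k^0$ be the Dirichlet eigenvalues of $\Pi^2$ on $\Lambda_n(x)$. The diamagnetic inequality gives $ke^{-t\lambda_k^0}\le(6L_n)^d(4\pi\hbar^2t)^{-d/2}$. Taking $t=1/\lambda_k^0$, we get $\lambda_k^0\ge C^{-1}\hbar^2k^{2/d}L_n^{-2}$. Since $\hbar\ge1/L_n$ and $|V^{n,x}|\le L_n+1$, for $k>L_n^{3d}$ we have
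\[
\lambda_k(n,x)\ge C^{-1}L_n^2-L_n-1\ge\theta+1 .
\]
As $x$ is not resonant, all the $\lambda_k(n,x)$ are at distance at least $2\eps_n$ from $E$. Replacing $V^{n,x}$ by $V$ changes the operator by at most $\eps_n$ in norm. This proves point 1.

For point 2, split the sum defining $\tau_{n-1}(y)$ according to whether $z\in Q_{4L_n}(x)$. Alternative 2 fails at $x$, so \eqref{tail} gives
\[
\tau_{n-1}(y)\le\tau_n(x)+L_ne^{-\sqrt{L_{n-1}}}\le\eps_{n-1}^2+L_{n-1}^{3/2}e^{-\sqrt{L_{n-1}}}\le\eps_{n-1}.\qedhere
\]
\end{proof}

\section{Localization below the percolation threshold}

Set
\[
C_1=6+\log(4/r^2),\qquad C_0=8L_0^2C_1^2/r^2 .
\]
Fix $E_0\le\theta-C_0\hbar$ and define
\begin{equation}\label{m}
\mu=\frac1\hbar\sqrt{\frac{\theta-E_0}2},\qquad m=\frac{\mu r}{2L_0},\qquad\text{so that}\quad m\ge C_1\hbar^{-1/2}.
\end{equation}
For $n\ge0$ let $\ell_n=L_{\max(n,n_1)}$. If $n_1\ge1$, then $L_{n_1}\le\hbar^{-3/2}$ by \eqref{scales}. In all cases,
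\begin{equation}\label{ell}
\ell_n\le\ell_{n+1}\le(L_n/\hbar)^{3/2}.
\end{equation}

Let $\psi$ be a solution at an energy $E\le E_0$. We call $x$ \emph{$n$-good} for $\psi$ if
\[
\|\psi\|_{Q_{L_n}(x)}\le e^{-m\kappa_nL_n}\|\psi\|_{\Lambda_n(x)},
\]
and \emph{$n$-bad} otherwise. Three deterministic lemmas will produce good points. The first says that, in a regular cube, $\psi$ is controlled on a set by its values on a thin surrounding layer.

\begin{lemma}\label{layer}
Let $L_0$ be large, $L\ge L_0$ and $0<s\le1$. Let $\Lambda$ be $(L,E)$-regular, and let $F$ be compact with $\{\dist(\cdot,F)<s\}\subset\Lambda$. With $S=\{0<\dist(\cdot,F)<s\}$,
\[
\|\psi\|_F\le s^{-2}e^{2L^{1/4}}\|\psi\|_S .
\]
\end{lemma}

\begin{proof}
Write $D=\dist(\cdot,F)$. Take a smooth $\chi$ equal to $1$ on $\{D\le s/3\}$ and to $0$ on $\{D\ge2s/3\}$, with $|\nabla\chi|_2\le C/s$ and $|\Delta\chi|\le C/s^2$. Take a $(C/s)$-Lipschitz function $0\le\zeta\le1$, compactly supported in $S$ and equal to $1$ on $\{s/3\le D\le2s/3\}$.

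Since $E-V\le2L$ on $\Lambda$, identity \eqref{agmon} gives $\|\Pi(\zeta\psi)\|\le Cs^{-1}\sqrt L\,\|\psi\|_S$. Moreover,
\[
(H-E)(\chi\psi)=-2i\hbar\nabla\chi\cdot\Pi(\zeta\psi)-\hbar^2(\Delta\chi)\psi .
\]
Regularity now yields $\|\chi\psi\|\le Cs^{-2}\sqrt L\,e^{L^{1/4}}\|\psi\|_S$, and $C\sqrt L\le e^{L^{1/4}}$ for $L_0$ large.
\end{proof}

The second lemma is a tunneling estimate in the manner of Agmon (1982).

\begin{lemma}\label{start}
If $T_r(x)>\theta$ and $\Lambda_0(x)$ is $(\ell_0,E)$-regular, then $x$ is $0$-good.
\end{lemma}

\begin{proof}
Let $O$ be the open set of points at distance less than $3r$ from $\{V\le\theta\}$. Let $G$ be the component of $O\cup Q_{L_0}(x)$ that contains $Q_{L_0}(x)$. Then $G\subset Q_{2L_0}(x)$. Otherwise a path in $O$ would join $\partial Q_{L_0}(x)$ to $\partial Q_{2L_0}(x)$, giving $T_r(x)\le\theta$.

Put $D=\dist(\cdot,\overline G)$. The boundary of $G$ does not meet $O$. Hence $V>\theta$ on the set $B=\{0<D<3r\}\subset\Lambda_0(x)$, and so $V-E\ge2\hbar^2\mu^2$ on $B$.

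Let $\zeta=\sinh(\mu\min(D,3r-D))$ on $B$, and $\zeta=0$ elsewhere. Then $|\nabla\zeta|_2^2\le\mu^2(1+\zeta^2)\one_B$ almost everywhere. By \eqref{agmon},
\[
2\int\zeta^2|\psi|^2\le\int_B(1+\zeta^2)|\psi|^2,\qquad\text{so}\qquad\|\zeta\psi\|\le\|\psi\|_{\Lambda_0(x)} .
\]
Apply Lemma~\ref{layer} with $F=\{D\le r\}$ and $s=r$. On $S=\{r<D<2r\}$ we have $\zeta\ge\sinh(\mu r)\ge\frac14e^{2mL_0}$. Therefore
\[
\|\psi\|_{Q_{L_0}(x)}\le4r^{-2}e^{2\ell_0^{1/4}}e^{-2mL_0}\|\psi\|_{\Lambda_0(x)} .
\]
By \eqref{m} and \eqref{ell}, $\log(4r^{-2})+2\ell_0^{1/4}\le mL_0$, which finishes the proof.
\end{proof}

The third lemma passes from one scale to the next through concentric shells. This device appears, for instance, in Chulaevsky (2012).

\begin{lemma}\label{step}
Let $L_0$ be large. Suppose that $\Lambda_{n+1}(x)$ is $(\ell_{n+1},E)$-regular and that $x$ does not have $J_n$ separated $n$-bad children. Then $x$ is $(n+1)$-good.
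\end{lemma}

\begin{proof}
Let $N_j=\|\psi\|_{Q_{(2j+1)L_n}(x)}$, which is nondecreasing in $j$. Consider the $J_n^2-1$ integers $j$ with $J_n^2\le2j\le3J_n^2-3$. Up to a null set, the shell
\[
S_j=Q_{(2j+1)L_n}(x)\setminus Q_{(2j-1)L_n}(x)
\]
is the union of the cubes $Q_{L_n}(y)$ over the children $y$ with $|y-x|=2jL_n$. Call $j$ \emph{clean} if all these children are $n$-good.

A maximal separated family of bad children has at most $J_n-1$ members, and every bad child is within distance $6L_n$ of one of them. So at most $7(J_n-1)$ indices are not clean, and at least $J_n^2-7J_n$ are clean.

Let $j$ be clean. A point lies in at most $3^d$ of the cubes $\Lambda_n(y)$, so
\[
\|\psi\|_{S_j}\le3^{d/2}e^{-m\kappa_nL_n}N_{j+1}.
\]
Lemma~\ref{layer}, with $F=\overline{Q_{(2j-1)L_n}(x)}$ and $s=1$, gives $N_j\le(1+e^{2\ell_{n+1}^{1/4}})\|\psi\|_{S_j}$. Hence, for $L_0$ large,
\[
N_j\le\exp\big(3\ell_{n+1}^{1/4}-m\kappa_nL_n\big)N_{j+1}.
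\]
By \eqref{ell}, \eqref{m} and \eqref{scales},
\[
3\ell_{n+1}^{1/4}\le3(L_n/\hbar)^{3/8}\le\tfrac12mL_n^{3/4}\le m\kappa_nL_n/J_n .
\]
We multiply these bounds over the clean indices and use $N_j\le N_{j+1}$ for the others. This gives
\[
\|\psi\|_{Q_{L_{n+1}}(x)}\le\exp\Big(-m\kappa_nL_{n+1}\big(1-\tfrac1{J_n}\big)\big(1-\tfrac7{J_n}\big)\Big)\|\psi\|_{\Lambda_{n+1}(x)} .
\]
Since $\kappa_n(1-1/J_n)(1-7/J_n)\ge\kappa_{n+1}$, the point $x$ is $(n+1)$-good.
\end{proof}

We can now join the inductions of Sections 3 and 4.

\begin{theo}\label{join}
Let $n\ge n_1$ and let $\psi$ be a solution at an energy $E\le E_0$. If $Y_n(x)<\kappa_n$, $\tau_n(x)\le\eps_n$, and $x$ is not $(n,E)$-singular, then $x$ is $n$-good for $\psi$.
\end{theo}

\begin{proof}
For $n\ge n_1$, call $x$ \emph{$n$-admissible} if $\tau_n(x)\le\eps_n$ and $x$ is not $(n,E)$-singular. For $n<n_1$, call $x$ $n$-admissible if $\Lambda_n(x)$ is $(L_{n_1},E)$-regular. We prove, for all $n\ge0$, that an $n$-admissible point with $Y_n(x)<\kappa_n$ is $n$-good.

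For such a point, $\Lambda_n(x)$ is $(\ell_n,E)$-regular. This is the definition if $n<n_1$. Otherwise it follows from Lemma~\ref{regular}, since $w_n(x)\le Y_n(x)<1$.

For $n=0$, we have $X(x)<1$. Hence $T_r(x)>\theta$, and Lemma~\ref{start} applies.

Now let $x$ be $(n+1)$-admissible with $Y_{n+1}(x)<\kappa_{n+1}$. In any separated family of its children, at most three fail to be $n$-admissible. Indeed, if $n<n_1$, all children inherit regularity from $\Lambda_{n+1}(x)$. If $n\ge n_1$, this follows from point 2 of Lemma~\ref{regular} and the failure of alternative 3 at $x$.

Suppose that $x$ had $J_n$ separated $n$-bad children. By the induction hypothesis, at least $J_n-3$ of them would satisfy $Y_n\ge\kappa_n$. Then \eqref{Y} would give $Y_{n+1}(x)\ge(1-3/J_n)\kappa_n\ge\kappa_{n+1}$, a contradiction. So Lemma~\ref{step} applies.
\end{proof}

The main result follows. Recall that $E_*>-\infty$ by Lemma~\ref{finite}.

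\begin{theo}\label{main}
Assume {\rm (A1)--(A3)} and let $\theta<E_*$. There are $c,C_0>0$, depending only on $d$, $K$ and $\theta$, with the following properties. For every $\hbar\in(0,1]$ and every $A\in C^1(\R^d;\R^d)$, with $I=(-\infty,\theta-C_0\hbar]$:
\begin{enumerate}
\item Almost surely, the spectrum of $H$ in $I$ is pure point.
\item Almost surely, every eigenfunction $\psi$ with eigenvalue $E\in I$ satisfies
\[
\limsup_{|x|\to\infty}\frac{\log\|\psi\|_{Q_1(x)}}{|x|}\le-\frac{c\sqrt{\theta-E}}{\hbar}.
\]
\item For every $p>0$,
\[
\E\sup_{t\in\R}\big\||x|^pe^{-itH}\one_I(H)\one_{Q_1(0)}\big\|<\infty .
\]
\end{enumerate}
\end{theo}

\begin{proof}
For $n\ge n_1$ and $|y|\ge8L_n$, let $\mathcal A_n(y)$ be the event that $Y_n<1/2$ and $\tau_n\le\eps_n$ at both $0$ and $y$, and that no $E$ makes both points $(n,E)$-singular. By Theorem~\ref{sparse}, \eqref{tau} and Theorem~\ref{pairs},
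\begin{equation}\label{prob}
\sup_y\PP(\mathcal A_n(y)^c)=O(L_n^{-p})\qquad\text{for every }p .
\end{equation}
Fix $E_0\le\theta-C_0\hbar$. On $\mathcal A_n(y)$, Theorem~\ref{join} shows that for every solution at an energy $E\le E_0$, at least one of $0$ and $y$ is $n$-good.

We deduce points 1 and 2 as in von Dreifus and Klein (1989). By the Borel--Cantelli lemma, almost surely for all large $n$, the event $\mathcal A_n(y)$ occurs for every $y\in2L_n\Z^d$ with $8L_n\le|y|\le L_n^2$.

Let $\psi\ne0$ be a solution at $E\le E_0$ such that $\|\psi\|_{Q_R(0)}$ grows at most polynomially in $R$. If $0$ were $n$-good for infinitely many $n$, then $\psi$ would vanish. So for large $n$ all the above points $y$ are $n$-good. Since $3^{d/2}e^{-mL_n/2}\le e^{-mL_n/4}$ for large $n$, they satisfy
\begin{equation}\label{iterate}
\|\psi\|_{Q_{L_n}(y)}\le e^{-mL_n/4}\max\big\{\|\psi\|_{Q_{L_n}(y')}:\ y'\in2L_n\Z^d,\ |y'-y|\le2L_n\big\}.
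\end{equation}

Given $x$ with $|x|$ large, choose $n$ with $20L_n\le|x|<20L_{n+1}$. Up to a null set, $Q_1(x)$ is covered by at most $2^d$ cubes $Q_{L_n}(y)$ with $y\in2L_n\Z^d$ and $|y-x|\le2L_n$. From each of them we iterate \eqref{iterate} $\lfloor|x|/(4L_n)\rfloor$ times. This is allowed, because the centers used stay within $|x|/2$ of $x$. The number of steps is at least $|x|/(8L_n)$, so
\[
\|\psi\|_{Q_1(x)}\le2^de^{-m|x|/32}\|\psi\|_{Q_{2|x|}(0)} .
\]
Thus $\psi\in L^2$, and $\psi$ decays at rate at least $m/32$.

By Lemma~\ref{trace} and Theorem~\ref{expansion}, the spectral measure on $(-\infty,E_0]$ is carried by eigenvalues. This proves point 1. For point 2, apply the above to the countably many values $E_0=\theta-2^jC_0\hbar$, $j\ge0$. For each $E\in I$, one of them satisfies $E\le E_0$ and $\theta-E_0\ge(\theta-E)/2$. By \eqref{m}, point 2 holds with $c=r/(128L_0)$.

For point 3 we argue as in Germinet and Klein (2001). Take $E_0=\theta-C_0\hbar$, and let $(\psi_k)$ be an orthonormal basis of eigenfunctions for the range of $\one_I(H)$. For $|x|$ large choose $n$ with $8L_n\le|x|<8L_{n+1}$. Then
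\[
\sup_t\big\|\one_{Q_1(x)}e^{-itH}\one_I(H)\one_{Q_1(0)}\big\|\le\sum_k\|\psi_k\|_{Q_1(x)}\|\psi_k\|_{Q_1(0)} .
\]
The sum is always at most $\mathcal T(Q_1(0)\cup Q_1(x))$. On $\mathcal A_n(x)$ it is at most $e^{-mL_n/2}\mathcal T(\Lambda_n(0)\cup\Lambda_n(x))$. By Lemma~\ref{trace} and the Cauchy--Schwarz inequality, the expectation of the left side is
\[
O\big(L_n^de^{-mL_n/2}+\PP(\mathcal A_n(x)^c)^{1/2}\big).
\]
Since $L_n\ge(|x|/8)^{2/3}$, this decays faster than any power of $|x|$, by \eqref{prob}. Multiplying by $(1+|x|)^p$ and summing over $x\in\Z^d$ gives point 3.
\end{proof}

\noindent\textbf{Remark I}: Under either hypothesis of Fischer, Leschke and M\"uller (2000), $K$ is H\"older continuous, nonnegative, integrable and polynomially decaying. The spectral density is then continuous and positive at $0$, so (A1)--(A3) hold. With $\hbar=1$, Theorem~\ref{main} contains their low-energy statement, without the mixing condition, and adds exponential decay and dynamical localization.

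\medskip
\noindent\textbf{Remark II}: Take $\hbar=g^{-1/2}$ with $g\ge1$. Then Theorem~\ref{main} gives localization for $-\Delta+gV$ on $(-\infty,\theta g-C_0\sqrt g\,]$.

\section{Examples and illustrations}

Assumption (A2) holds for every nonconstant mixture $K(x)=\int e^{-s|x|_2^2}F(ds)$, since the spectral measure then dominates a positive, radially decreasing density. Theorem~\ref{main} therefore applies, in every dimension, to the squared exponential covariance, to all Mat\'ern covariances, and to
\[
\big(1+|x|_2^{\alpha}\big)^{-\beta/\alpha}\quad(0<\alpha\le2,\ \beta>0),\qquad\qquad
\big(1+\log(1+|x|_2^2)\big)^{-\gamma}\quad(\gamma>1).
\]
The first of these is the generalized Cauchy family of Gneiting and Schlather (2004), including its long memory range $\beta\le d$. The second decays more slowly than every power.

To identify $E_*$ we use known results on Gaussian percolation. The three points below are due, respectively, to Muirhead, Rivera and Vanneuville (2023), Severo (2022) and Muirhead (2024).

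\begin{theo}\label{sharp}
\begin{enumerate}
\item Let $d=2$. Suppose that $V$ is isotropic and $C^3$, that the support of $\nu$ contains an open disc, and that $K(x)(\log\log|x|)^{2+\eps}\to0$ for some $\eps>0$. Then $E_p=0$. For $E<0$ and $a>0$, the probability that $\{V\le E\}$ crosses $[0,R]\times[0,aR]$ from left to right tends to $0$ as $R\to\infty$.
\item Let $d\ge2$ and $K(x)=e^{-|x|_2^2/2}$, the Bargmann--Fock covariance. For $E<E_p$, the probability that $\{V\le E\}$ joins a unit ball to distance $R$ decays exponentially in $R$.
\item $E_*=E_p$ for the fields in Muirhead's class $\mathcal F$, which have a finite-range decomposition and algebraically decaying correlations.
\end{enumerate}
\end{theo}

Combining this with Theorem~\ref{main} gives the localization half of the prediction of Ziman, Zallen and Scher.

\begin{theo}\label{ziman}
Suppose that $V$ satisfies {\rm (A1)--(A3)} and is one of the following: an isotropic $C^3$ field on $\R^2$, the Bargmann--Fock field on $\R^d$ with $d\ge2$, or a field of the class $\mathcal F$. For every $E_0<E_p$ there are $\hbar_0,c>0$ such that the following holds for $\hbar\le\hbar_0$. Almost surely, $H$ has pure point spectrum in $(-\infty,E_0]$, with eigenfunctions decaying at rate at least $c/\hbar$. Point 3 of Theorem~\ref{main} holds on this interval. In the planar isotropic case, $E_0$ can be any negative number.
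\end{theo}

\begin{proof}
In each case $E_*=E_p$. In the first case, (A3) implies $\rho(t)\log t\to0$, so point 1 of Theorem~\ref{sharp} applies. The event $\Cross(E,R)$ forces a crossing of one of four $R\times4R$ rectangles in the short direction, which gives $E_*\ge0=E_p$. In the second case, cover $\partial Q_R(0)$ by $O(R^{d-1})$ unit balls and use point 2. The third case is point 3.

Now choose $\theta\in(E_0,E_p)$ and apply Theorem~\ref{main} with $\hbar_0=\min\{1,(\theta-E_0)/C_0\}$.
\end{proof}

\section{Concluding remarks}

For Gaussian potentials satisfying (A1)--(A3), the localized phase extends, as $\hbar\to0$, at least to the level $E_*$. Where the percolation transition is known to be sharp, this level is the classical threshold $E_p$. The proof uses the decay of correlations only in \eqref{series}, and the resonance estimates hold uniformly in the long-range part of the field.

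Several questions remain. We prove nothing above $E_p$, so the other half of the prediction, for $d\ge3$, is untouched. We do not prove that $E_*=E_p$ for all fields satisfying (A1)--(A3), and Theorem~\ref{ziman} relies on the cited results for this equality. Assumption (A2) excludes monochromatic random waves, for which Lemma~\ref{split} is not available. Finally, we do not know whether (A3) can be weakened.

\section*{References}
\begingroup
\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Agmon, S. (1982). \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}. Princeton University Press.

Anderson, P. W. (1958). Absence of diffusion in certain random lattices. \emph{Phys. Rev.} 109, 1492--1505.

Bogachev, V. I. (1998). \emph{Gaussian Measures}. American Mathematical Society.

Chulaevsky, V. (2012). Direct scaling analysis of localization in single-particle quantum systems on graphs with diagonal disorder. \emph{Math. Phys. Anal. Geom.} 15, 361--399.

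Combes, J.-M. and Hislop, P. D. (1996). Landau Hamiltonians with random potentials: localization and the density of states. \emph{Comm. Math. Phys.} 177, 603--629.

von Dreifus, H. and Klein, A. (1989). A new proof of localization in the Anderson tight binding model. \emph{Comm. Math. Phys.} 124, 285--299.

von Dreifus, H. and Klein, A. (1991). Localization for random Schr\"odinger operators with correlated potentials. \emph{Comm. Math. Phys.} 140, 133--147.

Filoche, M., Pelletier, P., Delande, D. and Mayboroda, S. (2023). Anderson mobility edge as a percolation transition. arXiv:2309.03813.

Fischer, W., Leschke, H. and M\"uller, P. (2000). Spectral localization by Gaussian random potentials in multi-dimensional continuous space. \emph{J. Stat. Phys.} 101, 935--985.

Fr\"ohlich, J. and Spencer, T. (1983). Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.} 88, 151--184.

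Germinet, F. and Klein, A. (2001). Bootstrap multiscale analysis and localization in random media. \emph{Comm. Math. Phys.} 222, 415--448.

Gneiting, T. and Schlather, M. (2004). Stochastic models that separate fractal dimension and the Hurst effect. \emph{SIAM Rev.} 46, 269--282.

Ibragimov, I. A., Sudakov, V. N. and Tsirelson, B. S. (1976). Norms of Gaussian sample functions. \emph{Lecture Notes in Math.} 550, 20--41.

Ikebe, T. and Kato, T. (1962). Uniqueness of the self-adjoint extension of singular elliptic differential operators. \emph{Arch. Rational Mech. Anal.} 9, 77--92.

Kirsch, W., Stollmann, P. and Stolz, G. (1998). Anderson localization for random Schr\"odinger operators with long range interactions. \emph{Comm. Math. Phys.} 195, 495--507.

Klopp, F. (1993). Localization for semiclassical continuous random Schr\"odinger operators II: the random displacement model. \emph{Helv. Phys. Acta} 66, 810--841.

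Muirhead, S. (2023). A sprinkled decoupling inequality for Gaussian processes and applications. arXiv:2302.06309.

Muirhead, S. (2024). Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition. \emph{Ann. Probab.} 52. arXiv:2206.10724.

Muirhead, S., Rivera, A. and Vanneuville, H. (2023). The phase transition for planar Gaussian percolation models without FKG. With an appendix by L. K\"ohler-Schindler. \emph{Ann. Probab.} 51. arXiv:2010.11770.

Muirhead, S. and Severo, F. (2024). Percolation of strongly correlated Gaussian fields I. Decay of subcritical connection probabilities. \emph{Probab. Math. Phys.} 5.

OpenAI (2026). Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, github.com/openai/math.

Poerschke, T., Stolz, G. and Weidmann, J. (1989). Expansions in generalized eigenfunctions of selfadjoint operators. \emph{Math. Z.} 202, 397--408.

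Severo, F. (2022). Sharp phase transition for Gaussian percolation in all dimensions. \emph{Ann. H. Lebesgue} 5. arXiv:2105.05219.

Simon, B. (1979). \emph{Functional Integration and Quantum Physics}. Academic Press.

Ueki, N. (2004). Wegner estimates and localization for Gaussian random potentials. \emph{Publ. Res. Inst. Math. Sci.} 40, 29--90.

Vrech, M., Major, J., Delande, D., Filoche, M. and Cherroret, N. (2025). From percolation transition to Anderson localization in one-dimensional speckle potentials. arXiv:2511.16460.

Wang, W.-M. (1997). Microlocalization, percolation, and Anderson localization for the magnetic Schr\"odinger operator with a random potential. \emph{J. Funct. Anal.} 146, 1--26.

Wegner, F. (1981). Bounds on the density of states in disordered systems. \emph{Z. Phys. B} 44, 9--15.

Zallen, R. and Scher, H. (1971). Percolation on a continuum and the localization-delocalization transition in amorphous semiconductors. \emph{Phys. Rev. B} 4, 4471--4479.

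Ziman, J. M. (1968). The localization of electrons in ordered and disordered systems I. Percolation of classical particles. \emph{J. Phys. C} 1, 1532--1538.

\endgroup
\end{document}
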